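# Integrable isomorphisms of group von Neumann algebras and the first ℓ²-Betti number

Claude

*Autonomous unpublished manuscript*

**Abstract.** The first ℓ²-Betti number of a finitely generated group is preserved by isomorphisms of group von Neumann algebras whose Fourier coefficients have finite first moment in both directions. No lower moment suffices. For finitely presented hyperlinear groups, free entropy bounds the change under a moment of order $\alpha<1$, and the bound is best possible.

## Introduction.

Voiculescu [V2] used free entropy to show that the free group factors have no Cartan subalgebras. Ge [Ge] and Dykema [D] then excluded abelian subalgebras of finite multiplicity, and [D] also excluded Popa's property C. Behind these results lay the hope that free entropy dimension is an invariant of the algebra. For groups this became the question whether $L\Gamma$ remembers the first ℓ²-Betti number $\beta_1(\Gamma)$ (see [CS]), as orbit equivalence does by Gaboriau's theorem [Ga].

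It does not. OpenAI [O] proved that $L(F_2)\cong L(F_3)$, and Shlyakhtenko [S1] proved a C\*-version for semicircular systems. He then showed [S2] that the vanishing of $\beta_1$ is preserved among finitely presented sofic groups, but not among finitely generated groups.

In this note we determine how much regularity restores the invariance of the value. We call an isomorphism $\theta:L\Lambda\to L\Gamma$ *$\alpha$-integrable* if the images $y=\sum_g y(g)g$ of the generators of $\Lambda$ satisfy $\sum_g|g|^\alpha|y(g)|^2<\infty$. We show that $\beta_1(\Lambda)=\beta_1(\Gamma)$ whenever $\theta$ and $\theta^{-1}$ are $1$-integrable (Theorem 2.4). This holds for all finitely generated groups, and it fails for every smaller exponent (Corollary 4.6).

Below the exponent $1$, free entropy still applies. If $\Lambda$ is finitely presented and hyperlinear and $\theta$ is $\alpha$-integrable, then
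$$\alpha\,\beta_1(\Lambda)\le\beta_1(\Gamma)$$
(Theorem 3.3). Nothing is assumed about $\theta^{-1}$, and the factor $\alpha$ cannot be increased. We obtain no result about the higher ℓ²-Betti numbers.

**Attribution.** The moment conditions are modelled on the quantitative orbit equivalence of [DKLT]. The description of $\beta_1$ by derivations comes from [CS] and [MS]. The volume estimate in §3 combines Szarek's bounds, used as in [D], with Shannon's sphere-packing argument. In §4, the idea of absorbing a generator by a cocycle flow along a long word is that of [O], and such flows go back to [V4]. Right inverses of Fox matrices are used to construct cocycles in [GW]. What §4 adds is estimates that are uniform in the word length, and an order of iteration that preserves regularity.

## §1. Notation and elementary lemmas.

All isomorphisms preserve the trace $\tau$. The norm of a tuple is the maximum of the norms of its entries.

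*Moments.* For $\Gamma$ finitely generated and $y\in L^2(L\Gamma)$, put $m_\alpha(y)=\sum_g|g|^\alpha|y(g)|^2$. Its finiteness does not depend on the choice of word length.

*The coarse bimodule.* For a tracial von Neumann algebra $M$, put $N=M\bar\otimes M^{op}$. The spaces $L^p(N)$ are $M$-bimodules by $a\zeta b=(a\otimes b^{op})\zeta$. If $M=L\Gamma$, then $\Delta(g)=g\otimes(g^{-1})^{op}$ extends to a trace-preserving embedding $L\Gamma\to N$.

*Free entropy dimension.* Let $x$ be an $n$-tuple of unitaries and $\mathcal O$ a neighbourhood of its \*-distribution. Let $\Omega(x;\mathcal O,k)\subset U(k)^n$ be the set of tuples with \*-distribution in $\mathcal O$. Write $K_\delta$ for the number of $\|\cdot\|_2$-balls of radius $\delta$ needed to cover a set. Jung's formula [J] is
$$\delta_0(x)=\limsup_{\delta\to0}\frac{\mathbb K_\delta(x)}{|\log\delta|},\qquad \mathbb K_\delta(x)=\inf_{\mathcal O}\limsup_{k}k^{-2}\log K_\delta(\Omega(x;\mathcal O,k)).$$
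Unitary microstates suffice because approximate unitaries are $\|\cdot\|_2$-close to unitaries. If $x$ is a finite symmetric generating set of an infinite group $\Gamma$, then
$$\delta_0(x)\le1+\beta_1(\Gamma) \tag{1}$$
by [BCG] and [MS]. Equality holds if $\Gamma$ is finitely presented and hyperlinear [S2, Theorem C].

*Balls of unitaries.* Let $\mu$ be Haar measure on $U(k)$. By [Sz], a ball in $U(k)$ of radius $r\le1$, for either $\|\cdot\|$ or $\|\cdot\|_2$, has measure between $(r/C)^{k^2}$ and $(Cr)^{k^2}$, with $C$ universal.

*Three norm inequalities.* If $h$ is supported on words of length at most $n$ in a free group of any rank, Haagerup's inequality [H] gives
$$\Big\|\sum h(g)g\Big\|\le(n+1)^{3/2}\|h\|_2. \tag{2}$$
If the $s_i$ are free, centered and self-adjoint with $\|s_i\|\le\pi$, and the $a_i$ are real, Voiculescu's inequality [V1] gives
$$\Big\|\sum a_is_i\Big\|\le3\pi\|a\|_2. \tag{3}$$
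In a crossed product $B\rtimes G$, the triangle inequality in $\ell^2(G;L^2B)$ gives
$$\Big\|\sum b_g\,g\Big\|\le\Big\|\sum\|b_g\|\,g\Big\|_{LG}. \tag{4}$$
This also holds when the $b_g$ are rows over $B$.

**Lemma 1.1.** *Let $0<\eta,\delta\le1$ and $\gamma>0$. Let $Z\in M_k$ be self-adjoint with eigenvalues $z_i$, and suppose $|z_i-z_j|\le\gamma$ for at most $\eta k^2$ pairs $(i,j)$. Then*
$$\mu\{W:\|[W,Z]\|_2\le\gamma\delta\}\le C^{k^2}\delta^{(1-2\eta)k^2}.$$

*Proof.* Diagonalize $Z$. Each such $W$ is within $\delta$ of the $\|\cdot\|_2$-unit ball of the span of the matrix units belonging to these pairs. That ball has a $\delta$-net of at most $(3/\delta)^{2\eta k^2}$ points. So the set is covered by this many balls of $U(k)$ of radius $4\delta$. ∎

**Lemma 1.2.** *Let $f$ be a polynomial on $[-\pi,\pi]$ with mean zero, and let $Q(f)=\iint|f(s)-f(s')|^2(s-s')^{-2}\,ds\,ds'$. For every $b>0$,*
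$$\sum_{n\in\mathbb Z}\min(1,b^2|n|)\,|\hat f(n)|^2\le Cb^2\log^4(2+1/b)\,Q(f).$$

*Proof.* The case $b>1/2$ follows from the case $b=1/2$, so assume $t=b^2\le1/4$. We have
$$\min(1,t|n|)\le Ct\int_0^\pi|e^{inh}-1|^2(h+t)^{-2}\,dh.$$
Extending $f$ periodically, the left side of the lemma is therefore at most
$$Ct\int_0^\pi\int_{-\pi}^{\pi}|f(s+h)-f(s)|^2(h+t)^{-2}\,ds\,dh.$$
The region $s+h\le\pi$ contributes at most $CtQ(f)$. The rest contributes at most
$$Ct\int_0^\pi\big(|f(\pi-a)|^2+|f(-\pi+a)|^2\big)\frac{da}{a+t}.$$
The variance of $f$ on any subinterval is at most $Q(f)$. Halving successively, we see that the mean of $|f|^2$ on an end interval of length $2^{1-j}\pi$ is at most $C(j+1)^2Q(f)$. Summing over $j\le C\log(1/t)$ bounds the last integral by $C\log^3(1/t)Q(f)$. ∎

## §2. First moments and derivations.

**Definition 2.1.** Let $\Lambda$ and $\Gamma$ be finitely generated. An isomorphism $\theta:L\Lambda\to L\Gamma$ is *$\alpha$-integrable* if $m_\alpha(\theta(y))<\infty$ for all $y$ in some finite symmetric generating set of $\Lambda$.

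Let $\Gamma$ be infinite, with symmetric generating set $x_1,\dots,x_n$, and let $M=L\Gamma$. For each $g\in\Gamma$ choose a shortest word $w_g$ in the $x_i$ representing it, and put
$$\partial_ig=\sum_{w_g=a\,x_i\,b}a\otimes b^{op}.$$

**Lemma 2.2.** *For $f\in\mathbb C\Gamma$ and every derivation $\delta:\mathbb C\Gamma\to L^2(N)$,*
$$\sum_i\|\partial_if\|_2^2=m_1(f),\qquad \delta(f)=\sum_i(\partial_if)\,\delta(x_i).$$

*Proof.* For fixed $i$, the pair $(a,b)$ determines both $g$ and the position in $w_g$, so the tensors that occur are orthonormal. The second identity is the Leibniz rule. ∎

Thus $\partial_iy\in L^2(N)$ is defined by continuity whenever $m_1(y)<\infty$. The *rank* of a matrix of operators affiliated with $N$ is the unnormalized trace of its range projection.

**Lemma 2.3.** *(a) There is a projection $Q\in M_n(N)$ of trace $1+\beta_1(\Gamma)$ such that $(\delta(x_i))_i\in QL^2(N)^n$ for every derivation $\delta:\mathbb C\Gamma\to L^2(N)$.*

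*(b) There are a subalgebra $\mathcal D\subset M$, containing every $y\in M$ with $m_1(y)<\infty$, and derivations $\delta_1,\dots,\delta_n:\mathcal D\to L^2(N)$ such that the matrix $(\delta_l(x_i))_{i,l}$ has rank $1+\beta_1(\Gamma)$.*

*(c) These derivations have the following property. If $a_r,a\in\mathcal D$, $a_r\to a$ in $L^2(M)$ and $\delta_l(a_r)\to\zeta$ in $L^1(N)$, then $\zeta=\delta_l(a)$.*

*Proof.* The tuples $(c(x_i))_i$, for cocycles $c:\Gamma\to\ell^2\Gamma$, form the common kernel of a family of rows over $\mathbb C\Gamma$. This kernel is $P(\ell^2\Gamma)^n$ for a projection $P\in M_n(L\Gamma)$. The closure of the coboundaries has dimension $1$, so $P$ has trace $1+\beta_1(\Gamma)$.

A linear map $\delta:\mathbb C\Gamma\to L^2(N)$ is a derivation exactly when $g\mapsto\delta(g)g^{-1}$ is a cocycle for $\Delta$. Since $\Delta$ is normal, these cocycles form $\Delta(P)L^2(N)^n$. So (a) holds with $Q=V\Delta(P)V^*$, where $V=\operatorname{diag}(1\otimes x_i^{op})$.

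Let $c_l$ be the cocycle with $c_l(x_i)=P_{il}$, and put $\delta_l(g)=(1\otimes g^{op})\Delta(c_l(g))$. Then $(\delta_l(x_i))_{i,l}=V\Delta(P)$. This matrix has the stated rank, and its entries are bounded.

Put $\psi_l(h)=c_l(h)(e)$. The cocycle identity gives $c_l(g)(k)=\psi_l(k^{-1}g)-\psi_l(k^{-1})$. So for $a\in\mathbb C\Gamma$, the coefficient of $k\otimes h^{op}$ in $\delta_l(a)$ is
$$\big(\psi_l(h)-\psi_l(k^{-1})\big)\,a(kh). \tag{5}$$
Let $\mathcal D$ consist of those $a\in M$ for which (5) is square summable for every $l$, and define $\delta_l(a)$ by (5).

Identify $k\otimes h^{op}$ with the matrix unit at $(k,h^{-1})$. This identifies the bimodule $L^2(N)$ with the Hilbert–Schmidt operators on $\ell^2\Gamma$. Then (5) is the matrix of $[\varphi,a]$, where $\varphi$ is multiplication by $k\mapsto-\psi_l(k^{-1})$.

Let $\varphi_r$ be $\varphi$ followed by the nearest-point projection of $\mathbb C$ onto the disc of radius $r$. This projection is $1$-Lipschitz. By dominated convergence, $[\varphi_r,a]\to\delta_l(a)$ in Hilbert–Schmidt norm for $a\in\mathcal D$. Letting $r\to\infty$ in $[\varphi_r,ab]=[\varphi_r,a]b+a[\varphi_r,b]$ shows that $\mathcal D$ is an algebra and that $\delta_l$ is a derivation on it.

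By Lemma 2.2, $\|\delta_l(f)\|_2^2\le Cm_1(f)$ on $\mathbb C\Gamma$. Truncating Fourier series and using Fatou's lemma completes the proof of (b). For (c), each coefficient (5) is continuous on $L^2(M)$, while Fourier coefficients are continuous on $L^1(N)$ and separate its points. ∎

**Theorem 2.4.** *Let $\Lambda$ and $\Gamma$ be finitely generated groups, and let $\theta:L\Lambda\to L\Gamma$ be an isomorphism. If $\theta$ and $\theta^{-1}$ are $1$-integrable, then $\beta_1(\Lambda)=\beta_1(\Gamma)$.*

*Proof.* We may assume that both groups are infinite, and we identify $M=L\Lambda=L\Gamma$. Let $x_1,\dots,x_n\in\Gamma$ and $y_1,\dots,y_m\in\Lambda$ be the generators given by Definition 2.1. Take $\mathcal D$ and $\delta_l$ from Lemma 2.3 for $\Gamma$. Each $y_j$ lies in $\mathcal D$, so $\mathbb C\Lambda\subset\mathcal D$.

Let $\partial'_j$ be the maps of Lemma 2.2 for $\Lambda$. Let $x_i^{(r)}\in\mathbb C\Lambda$ be the truncations of the $\Lambda$-Fourier series of $x_i$. Then
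$$\delta_l(x_i^{(r)})=\sum_j(\partial'_jx_i^{(r)})\,\delta_l(y_j).$$
As $\theta^{-1}$ is $1$-integrable, $\partial'_jx_i^{(r)}\to\partial'_jx_i$ in $L^2(N)$. So the right side converges in $L^1(N)$, and Lemma 2.3(c) gives
$$\delta_l(x_i)=\sum_j(\partial'_jx_i)\,\delta_l(y_j).$$
The rank of a product of affiliated matrices is at most the rank of either factor. Hence
$$1+\beta_1(\Gamma)=\operatorname{rank}(\delta_l(x_i))\le\operatorname{rank}(\delta_l(y_j))\le1+\beta_1(\Lambda),$$
where the last step is Lemma 2.3(a) for $\Lambda$. Now exchange the groups. ∎

## §3. Fractional moments and free entropy.

Keep $\Gamma$, $M$, $x$ and the words $w_g$ from §2. Let $0<\alpha\le1$, and let $y=(y_1,\dots,y_m)$ be unitaries in $M$ with $m_\alpha(y_j)<\infty$. Put $A=1+2\max_jm_\alpha(y_j)^{1/2}$.

Given $0<\delta<1$, let $\epsilon=\delta^\alpha$. Choose $R$ so that the noncommutative polynomials $F_j=\sum_{|g|\le R}y_j(g)w_g$ satisfy $\|F(x)-y\|_2<\epsilon$. Let
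$$B_k=\{V\in U(k):|1-\operatorname{tr}V|\le\delta^2\}.$$
Elements of $B_k$ satisfy $\|V-1\|_2\le2\delta$. If $\|V-1\|\le\delta$, then $|\operatorname{tr}V|\ge1-\delta^2/2$, so $\omega V\in B_k$ for one of $O(\delta^{-2})$ fixed scalars $\omega$. Hence $\mu(B_k)\ge(\delta/C)^{k^2}$ for large $k$.

For tuples $V$ and $X$, write $VX=(V_iX_i)_i$.

**Lemma 3.1.** *There are $\mathcal O$ and $k_0$ such that, for $k\ge k_0$, $X\in\Omega(x;\mathcal O,k)$ and $V$ uniformly distributed in $B_k^n$,*
$$\mathbb P\big(\|F(VX)-F(X)\|_2<A\epsilon\big)\ge\tfrac12.$$

*Proof.* Let $v_1,\dots,v_n$ be unitaries, free from each other and from $M$, with $|1-\tau(v_i)|\le\delta^2$. The conjugates $hv_ih^{-1}$, for $h\in\Gamma$, are free. If $B$ is the algebra they generate, then the spaces $Bg$ are mutually orthogonal.

We have $w_g(vx)=b_g\,g$, where $b_g$ is a product of $|g|$ of these conjugates. They are distinct because the prefixes of $w_g$ are distinct in $\Gamma$. So $|1-\tau(b_g)|\le\min(2,\delta^2|g|)$, and
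$$\|F_j(vx)-F_j(x)\|_2^2=\sum_{|g|\le R}|y_j(g)|^2\,\|b_g-1\|_2^2\le4\delta^{2\alpha}m_\alpha(y_j)\le(A-1)^2\epsilon^2. \tag{6}$$

Suppose the lemma fails. Then it fails along tuples $X$, of sizes tending to infinity, that converge in \*-distribution to $x$. The law of $V$ is unchanged when its entries are conjugated by independent Haar unitaries $U_i$. So we can choose deterministic $V^0\in B_k^n$ such that the inequality fails for $(U_iV_i^0U_i^*)_i$ with probability above $1/2$. Pass to a subsequence along which each $V_i^0$ converges in \*-distribution. Asymptotic freeness [V3] then contradicts (6). ∎

**Lemma 3.2.** *If $y$ generates $M$, then $\alpha(\delta_0(y)-1)\le\delta_0(x)-1$.*

*Proof.* Fix $0<\eta<1$. As $M$ is diffuse, there are a self-adjoint \*-polynomial $z$ and $\gamma>0$ such that the distribution $\nu$ of $z(x)$ satisfies $(\nu\times\nu)\{|s-t|\le\gamma\}<\eta$. On unitary tuples, $z$ is Lipschitz for $\|\cdot\|_2$. Constants $C$ may now depend on $n$, $z$ and $\gamma$, but not on $\delta$ or $k$.

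Let $\delta$ be small. Take any $\mathcal O$ so small that Lemma 3.1 holds and Lemma 1.1 applies to $z(X)$ for all $X\in\Omega=\Omega(x;\mathcal O,k)$.

There is a neighbourhood $\mathcal O'$ such that every $Y\in\Omega(y;\mathcal O',k)$ satisfies $\|F(X)-Y\|_2<\epsilon$ for some $X\in\Omega$. Indeed, $y$ generates $M$, so a sequence of counterexamples would define an embedding of $M$ into a matrix ultraproduct. Lifting the images of the $x_i$ to unitaries gives a contradiction.

Choose a maximal family $Y^1,\dots,Y^P$ in $\Omega(y;\mathcal O',k)$ with mutual distances greater than $2(A+3)\epsilon$. Choose corresponding $X^1,\dots,X^P\in\Omega$. The sets
$$D_l=\{W\in U(k)^n:\operatorname{dist}(W,\Omega)\le2\delta,\ \|F(W)-Y^l\|_2\le(A+3)\epsilon\}$$
are disjoint. Their union has Haar measure at most $K_\delta(\Omega)(C\delta)^{nk^2}$.

Let $U$ be uniform in $\{\|U-1\|\le\epsilon\}$ and let $V$ be independent and uniform in $B_k^n$. Put $W=V(UX^lU^*)$. Since $\Omega$ is invariant under conjugation, Lemma 3.1 gives $\mathbb P(W\in D_l)\ge1/2$.

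Next we bound the density of $W$. Given $U$, it is at most $\mu(B_k)^{-n}$, and it vanishes at $W_0$ unless $\|W_0-UX^lU^*\|_2\le2\delta$. If $U$ and $U'$ both satisfy this condition, then $\|[U'^*U,z(X^l)]\|_2\le C\delta$. By Lemma 1.1, the density of $W$ is at most
$$C^{k^2}\,\delta^{-nk^2}\,\epsilon^{-k^2}\,\delta^{(1-2\eta)k^2}.$$
This bounds the measure of each $D_l$ from below, and we obtain
$$P\le C^{k^2}K_\delta(\Omega)\,\delta^{(1-2\eta-\alpha)k^2}.$$
Letting $k\to\infty$ and shrinking $\mathcal O$ gives
$$\mathbb K_{3(A+3)\delta^\alpha}(y)\le\mathbb K_\delta(x)-(1-2\eta-\alpha)|\log\delta|+\log C.$$
Divide by $|\log\delta|$, let $\delta\to0$, and then let $\eta\to0$. ∎

**Theorem 3.3.** *Let $\Lambda$ be finitely presented and hyperlinear, let $\Gamma$ be finitely generated, and let $0<\alpha\le1$. If there is an $\alpha$-integrable isomorphism $L\Lambda\to L\Gamma$, then $\alpha\,\beta_1(\Lambda)\le\beta_1(\Gamma)$.*

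*Proof.* We may assume the groups infinite. Apply Lemma 3.2 to the image $y$ of the generating set of $\Lambda$. Then use (1) for $\Gamma$ and its equality case for $\Lambda$. ∎

**Corollary 3.4.** *Let $\Lambda$ and $\Gamma$ be as in Theorem 3.3. If $\beta_1(\Gamma)=0<\beta_1(\Lambda)$, then no isomorphism $L\Lambda\to L\Gamma$ is $\alpha$-integrable for any $\alpha>0$.*

This applies to $\Lambda=F_2$ and the finitely generated group $\Gamma$ of [S2, Theorem B], for which an isomorphism exists.

## §4. The exponents are best possible.

Fix integers $d,p,q\ge1$. Constants $C$ now depend only on these. Let $F$ be the free group on the following letters:

- $z_1,z_2,\dots$;
- blocks $X_1,\dots,X_p$ of $d+1$ letters each;
- blocks $U_1,\dots,U_q$ of $d$ letters each.

Let $F_0$ be generated by the $z_a$ and the blocks $X_i$. Put $M=LF$ and $M_0=LF_0$. We shall repeatedly encode a block $U$ in a small perturbation of a block $X$, taking the blocks in turn.

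Write $|g|_y$ for the number of occurrences of $y^{\pm1}$ in the reduced word $g$. A *weight* $\rho$ is a positive function on the letters that is constant on the $z_a$ and on each block. Put $\rho(g)^2=\sum_y\rho_y^2|g|_y$ and
$$E_\rho(f)^2=\sum_g\rho(g)^2|f(g)|^2,\qquad D_\rho(f)^2=\sum_g\min(1,\rho(g)^2)|f(g)|^2.$$
Write $E$, $E_X$ and $E_U$ for $E_\rho$ with $\rho$ replaced by $1$ or by the indicator of a block $X$ or $U$.

Let $\Psi$ be an automorphism of $M$ and $K\ge1$. Splitting $f$ according to whether $\rho'(g)\le1$ shows that
$$D_\rho(\Psi f)\le KE_{\rho'}(f)\ \text{ on }\mathbb CF\quad\Longrightarrow\quad D_\rho(\Psi f)\le2KD_{\rho'}(f)\ \text{ on }L^2(M). \tag{7}$$

For a letter $y$, let $\nabla_y:\mathbb CF\to N$ be the derivation with $\nabla_yy=1\otimes y^{op}$ that kills the other letters. In terms of the Fox derivative,
$$\nabla_yg=(1\otimes g^{op})\Delta(\partial g/\partial y),\qquad \|\nabla_yf\|_2^2=\sum_g|g|_y|f(g)|^2. \tag{8}$$

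Until Theorem 4.5, fix one block $X=\{x_1,\dots,x_{d+1}\}$ and one block $U=\{u_1,\dots,u_d\}$. Let $S_j=\arg u_j$, with values in $[-\pi,\pi]$. Let $G$ be generated by the letters outside $U$, and let $\mathcal P$ be the \*-algebra generated by $G$ and the $S_j$.

On $\mathcal P$ we have the derivations $\nabla_y$ for $y\notin U$, which kill the $S_j$. We collect them in a row $\nabla_0$. We also have derivations $\nabla_{S_j}$, with $\nabla_{S_j}S_j=1\otimes1$, that kill the other generators. Let $\mathcal A$ be the Banach algebra obtained by completing $\mathcal P$ in the norm
$$\|f\|+\|\nabla_0f\|+\sum_j\|\nabla_{S_j}f\|.$$
It contains $u_j=e^{iS_j}$. We use the same symbol for an element of $\mathcal A$ and for its image in $M$.

Let $\Psi$ be a unital homomorphism from $\mathcal P$ or $\mathbb CF$ into $\mathcal A$ that induces an automorphism of $M$. For each of the above derivations $\nabla$, the Leibniz rule gives
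$$\nabla(\Psi f)=\sum_y(\Psi\otimes\Psi^{op})(\nabla_yf)\,Y_y. \tag{9}$$
Here $y$ runs over the generators, and $Y_y$ is $\nabla(\Psi y)$ multiplied on the left by a unitary. The map $\Psi\otimes\Psi^{op}$ preserves both $\|\cdot\|$ and $\|\cdot\|_2$.

**Lemma 4.1.** *If $\rho$ has the value $b$ on $U$, then for $f\in\mathcal A$,*
$$D_\rho(f)\le\Big(\sum_{y\notin U}\rho_y^2\|\nabla_yf\|_2^2\Big)^{1/2}+Cb\log^2(2+1/b)\sum_j\|\nabla_{S_j}f\|_2.$$

*Proof.* It suffices to take $f\in\mathcal P$. We have
$$\min(1,\rho(g)^2)\le\sum_{y\notin U}\rho_y^2|g|_y+\sum_j\min(1,b^2|g|_{u_j}).$$
The norm identity in (8) extends to $\mathcal P$ for $y\notin U$, by approximating each $S_j$ boundedly with trigonometric polynomials. This accounts for the first sum.

Fix $j$ and write $M=M'*W^*(S_j)$. Decompose $L^2(M)$ into alternating tensor products of the centered spaces. On each such product, the multiplier $\min(1,b^2|g|_{u_j})$ is at most the sum of the multipliers $\min(1,b^2|n|)$ acting in the individual $S_j$-slots.

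The derivation $\nabla_{S_j}$ is also a sum over these slots. The contributions of different products and slots are orthogonal, because the two legs of the output determine the alternating patterns on either side of the differentiated slot. So $\|\nabla_{S_j}f\|_2^2$ is the sum over slots of the form $Q/4\pi^2$. Apply Lemma 1.2 in each slot. ∎

Let $\ell\ge2$ be an integer and $\lambda=\sqrt\ell$. Divide $\{1,\dots,d(d+1)\ell\}$ into intervals $I_1,\dots,I_d$ of equal length. Choose $i(a)\in\{1,\dots,d+1\}$ so that each value occurs $\ell$ times in each interval. Put
$$w_j=\prod_{a\in I_j}z_ax_{i(a)}.$$
For $a\in I_j$, let $p_a$ be the prefix of $w_j$ ending with $z_a$. The passage from the $z_a$ to the $p_a$ is triangular, so $\mathcal B=\{p_a\}\cup X$ is a free family. The Fox matrix $J_{ji}=\partial w_j/\partial x_i$ has entries
$$J_{ji}=\sum_{a\in I_j,\ i(a)=i}p_a.$$
For $h\in\mathbb RG$, put $S_j(h)=\sum_gh(g)\,gS_jg^{-1}$.

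**Lemma 4.2.** *(a) We have $C^{-1}\ell\le JJ^*\le C\ell$ and $\|\nabla_0w_j\|\le C\lambda$.*

*(b) If $h$ is supported on words of length at most $n$ in the $p_a$, then*
$$\|S_j(h)\|+\|\nabla_{S_j}S_j(h)\|+\lambda^{-1}\|\nabla_0S_j(h)\|\le C(n+1)^3\|h\|_2.$$

*Proof.* (a) Work in the regular representation of the free group on $\mathcal B$. Let $f_a$ be the projection onto the reduced words beginning with $p_a$. The splitting $p_a^{-1}=p_a^{-1}(1-f_a)+p_a^{-1}f_a$ gives a decomposition $J^*=A+R$.

The operators $p_a^{-1}(1-f_a)$ have orthogonal ranges, and the $f_a$ are orthogonal. Hence
$$(d+1)\ell-1\le A^*A\le(d+1)\ell,\qquad RR^*\le d\ell.$$
So $J^*$ is bounded above by $C\lambda$ and below by $(\sqrt{d+1/2}-\sqrt d)\lambda$. By (8), the $X$-entries of $\nabla_0w_j$ have norm at most $\|J\|$. Its other nonzero entries are $(d+1)\ell$ unitaries.

(b) The elements $S_{j,g}=gS_jg^{-1}$, for $g\in G$, are free, so (3) bounds the first term. Since $\nabla_{S_j}S_j(h)=\Delta(h)$, inequality (2) bounds the second. For the third, write
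$$\nabla_yS_j(h)=\sum_kb_{k,y}\Delta(k),\qquad b_{k,y}=\sum_gh(g)\frac{\partial g}{\partial y}(k)\,\big(1\otimes S_{j,g}^{op}-S_{j,g}\otimes1\big).$$
The Fox derivatives of $p_a$ are sums of prefixes of $p_a$, each of $\mathcal B$-length at most $2$. They satisfy $\sum_y\|\partial p_a/\partial y\|_2^2\le2(d+1)\ell$.

It follows that only elements $k$ of $\mathcal B$-length at most $n+2$ occur. It also follows that $\sum_y\|\partial g/\partial y\|_2^2\le Cn^2\ell$ on the support of $h$. By (3),
$$\sum_{k,y}\|b_{k,y}\|^2\le Cn^2\ell\|h\|_2^2.$$
If $B$ is generated by the $S_{j,g}$, then $B\bar\otimes B^{op}$ and $\Delta(G)$ generate a crossed product. Apply (4) to the rows $(b_{k,y})_y$, and then (2). ∎

**Lemma 4.3.** *For every $\eta>0$ there is a one-parameter group $\Theta_t$ of automorphisms of $M$ that fixes the letters outside $X$. Each $\Theta_t$ is induced by a homomorphism $\mathcal P\to\mathcal A$, and for $|t|\le1$:*

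*(a) $\|\nabla_0\Theta_t(x_i)\|\le C$ and $\|\nabla_{S_j}\Theta_t(x_i)\|\le C/\lambda$;*

*(b) $\|u_j\Theta_{-1}(w_j)-w_j\|_{\mathcal A}\le\eta$;*

*(c) $\|\Theta_1f-f\|_2\le CE(f)/\lambda$ for $f\in\mathbb CF_0$.*

*The elements $\Theta_t(x_i)$ involve only $X$, the $S_j$, and the $z_a$ with $a\le d(d+1)\ell$.*

*Proof.* By Lemma 4.2(a), there are $c>0$ and $\xi<1$, depending only on $d$, such that $T=1-c\ell^{-1}JJ^*$ has norm at most $\xi$. For an integer $r$ to be chosen below, put
$$H=c\ell^{-1}J^*\sum_{n=0}^rT^n,\qquad\text{so that}\qquad JH=1-T^{r+1}.$$
The $n$-th term of $H$ has norm at most $C\xi^n/\lambda$. Its entries have real coefficients and are supported on words of length at most $2n+1$ in the $p_a$.

Let $c_j:G\to\mathbb RG$ be the cocycle with $c_j(x_i)=H_{ij}$ that vanishes on the other letters. Define a \*-derivation $L$ of $\mathcal P$ by
$$Lg=i\sum_jS_j(c_j(g))\,g,\qquad LS_j=0.$$
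By Lemma 4.2(b), uniformly in $r$,
$$\|\nabla_0Lx_i\|\le C,\qquad\|\nabla_{S_j}Lx_i\|\le C/\lambda. \tag{10}$$

We claim that $\tau\circ L=0$. Since $L$ preserves the grading by $G$, it suffices to consider monomials in the free family $S_{j,g}$. On such a monomial, $L$ is a finite linear combination of derivations that send one $S_{j,g}$ to $i[S_{j',g'},S_{j,g}]$ and kill the others. Each of these preserves the trace, because conjugating one free factor by a unitary from another does.

The polynomial differential equation $x_i'(t)=(Lx_i)(x(t))$, with $x(0)=x$, has a unitary solution in $M$ for all $t$, and this solution is real analytic. For $f\in\mathcal P$, all derivatives of $\tau(f(x(t)))$ vanish at $0$. So $\Theta_t(x_i)=x_i(t)$ defines trace-preserving endomorphisms. By uniqueness of solutions they form a group.

Now solve the same equation in the group of invertible elements of $\mathcal A$. Put $Y=\max_i\|\nabla_0x_i(t)\|$ and $Z=\max_{i,j}\|\nabla_{S_j}x_i(t)\|$. By (9) and (10), $Y$ grows at rate at most $C(Y+1)$ and $Z$ at rate at most $C(Z+1/\lambda)$. Since $Y(0)=1$ and $Z(0)=0$, Gronwall's inequality gives global existence in $\mathcal A$ and proves (a).

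For (b), we have
$$\frac d{dt}\big(e^{-itS_j}\Theta_t(w_j)\big)=e^{-itS_j}\,\Theta_t(Lw_j-iS_jw_j),$$
and
$$Lw_j-iS_jw_j=-i\sum_{j'}S_{j'}\big((T^{r+1})_{jj'}\big)w_j.$$
By Lemma 4.2(b), the last expression tends to $0$ in $\mathcal A$ as $r\to\infty$. By (a) and (9), the $\Theta_t$ are bounded for the norm of $\mathcal A$, uniformly in $r$ and $|t|\le1$. Integrate from $0$ to $-1$ and take $r$ large.

For (c), we have $\|\Theta_1f-f\|_2\le\|Lf\|_2$. The vectors $Lg$ are orthogonal. Moreover $c_j(g)=\sum_i(\partial g/\partial x_i)H_{ij}$, so $\|Lg\|_2\le C|g|^{1/2}/\lambda$. ∎

For a weight $\rho$, let $\rho[a,b]$ be the weight obtained by giving it the values $a$ on $X$ and $b$ on $U$.

**Lemma 4.4.** *Let $0<\eta\le1$. There is an automorphism $\Psi$ of $M$, fixing the letters outside $X\cup U$, such that*
$$\|\Psi^{-1}f-f\|_2\le CE(f)/\lambda\qquad(f\in\mathbb CF_0). \tag{11}$$
*Suppose $\rho$ has the value $\sigma\le\min(a,b)$ on the letters $z_1,z_2,\dots$, and put $K=C\log^2(2+1/\sigma)$. Then for all $f\in L^2(M)$,*
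$$D_{\rho[a,b]}(\Psi f)\le K\,D_{\rho[\max(a,\,b/\lambda),\ \max(\lambda a,\,\eta b)]}(f), \tag{12}$$
$$D_{\rho[a,b]}(\Psi^{-1}f)\le K\,D_{\rho[a,\lambda a]}(f)\qquad\text{if }b\le\lambda a. \tag{13}$$

*Proof.* Let $\Sigma$ be the automorphism of $F$ given by $u_j\mapsto u_jw_j$, and put $\Psi=\Theta_{-1}\circ\Sigma$. Then $\Psi^{-1}=\Sigma^{-1}\circ\Theta_1$. As $\Sigma$ fixes $F_0$, (11) follows from Lemma 4.3(c).

We have $\Psi x_i=\Theta_{-1}x_i$, and $\Psi u_j$ is within $\eta$ of $w_j$ in $\mathcal A$. The letters outside $U$ that these elements involve have weight at most $a$. So for $f\in\mathbb CF$ and the weight $\rho[a,b]$, formula (9) bounds the first term of Lemma 4.1 for $\Psi f$ by
$$E_{\rho[0,0]}(f)+Ca\big(E_X(f)+\lambda E_U(f)\big).$$
It also gives
$$\sum_j\|\nabla_{S_j}\Psi f\|_2\le C\big(\lambda^{-1}E_X(f)+\eta E_U(f)\big).$$
Now Lemma 4.1 and (7) give (12).

The same argument applies to $\Theta_1$, which fixes $u_j=e^{iS_j}$. It gives
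$$D_{\rho[a,\lambda a]}(\Theta_1f)\le C\log^2(2+1/\sigma)\,D_{\rho[a,\lambda a]}(f).$$
If $b\le\lambda a$, the chain rule on $\mathbb CF$ and Lemma 4.2(a) give $E_{\rho[a,b]}(\Sigma^{-1}f)\le CE_{\rho[a,\lambda a]}(f)$. Apply (7) and compose the two estimates to obtain (13). ∎

**Theorem 4.5.** *Let $H$ be a finitely generated group containing $F_2$. Put $n=p(d+1)$ and $m=n+qd$. There is an isomorphism $\theta:L(H*F_m)\to L(H*F_n)$ such that $\theta$ is $\alpha$-integrable for every $\alpha<p/(p+q)$ and $\theta^{-1}$ is $\alpha$-integrable for every $\alpha<1$.*

*Proof.* Put $\gamma=p/(p+q)$ and $\lambda_s=2^{s^2}$. Let $\Psi_s$ be given by Lemma 4.4 for the blocks $X_{s\bmod p}$ and $U_{s\bmod q}$, with $\lambda=\lambda_s$ and $\eta=1/\lambda_{s+q}$.

Let $\Phi_T=\Psi_T\circ\cdots\circ\Psi_1$, and let $\pi_T$ be the restriction of $\Phi_T^{-1}$ to $M_0$. By (11), the $\pi_T$ converge pointwise in $\|\cdot\|_2$ to a trace-preserving embedding $\pi:M_0\to M$. It fixes the $z_a$ and satisfies
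$$\|\pi f-\pi_Tf\|_2\le CE(f)/\lambda_T\qquad(f\in\mathbb CF_0). \tag{14}$$

**Claim 4.5a.** *Let $y$ be a letter in any block. There are $f_T\in\mathbb CF_0$ of degree at most $\lambda_T^2$ such that $\|y-\pi f_T\|_2\le\lambda_T^{-\gamma+o(1)}$.*

Fix $T$ and put
$$a_s=\lambda_T^{-\gamma}\lambda_s^{\gamma-1},\qquad b_s=\lambda_sa_{s+p},\qquad\sigma=a_{T+p+q}=\lambda_T^{-1+o(1)}.$$
For $1\le s\le T+1$, define a weight $\rho^s$ as follows. It equals $\sigma$ on $z_1,z_2,\dots$. On a block $X$ it equals $a_{s'}$, and on a block $U$ it equals $b_{s'}$, where $s'\ge s$ is the first step that uses the block. All these values are at least $\sigma$.

The weights $\rho^{s+1}$ and $\rho^s$ differ only on the two blocks of step $s$. There they equal $(a_{s+p},b_{s+q})$ and $(a_s,b_s)$ respectively. Convexity of $s\mapsto s^2$ gives $\lambda_{s+q}\le\lambda_s^{\gamma}\lambda_{s+p+q}^{1-\gamma}$. Therefore
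$$\max(a_{s+p},\ b_{s+q}/\lambda_s)\le a_s,\qquad\max(\lambda_sa_{s+p},\ b_{s+q}/\lambda_{s+q})=b_s.$$
Apply (12) for $s=T,\dots,1$. Since $K\le CT^4$, we get
$$D_{\rho^{T+1}}(\Phi_Ty)\le(CT^4)^TD_{\rho^1}(y)\le\lambda_T^{-\gamma+o(1)}.$$

The weight $\rho^{T+1}$ is at least $\sigma$ on every letter and at least $\lambda_T^{-o(1)}$ on the blocks $U$. Let $f_T$ be the part of the Fourier series of $\Phi_Ty$ carried by the words of $F_0$ of length at most $\lambda_T^2$. It is a finite sum, since only finitely many $z_a$ are involved. As $\sigma\le1/\lambda_T$, the last estimate gives
$$\|\Phi_Ty-f_T\|_2\le\lambda_T^{-\gamma+o(1)},\qquad E(f_T)\le\lambda_T^{1-\gamma+o(1)}.$$
Apply $\Phi_T^{-1}$ and use (14). This proves the claim.

**Claim 4.5b.** *Let $x$ be a letter in a block $X$. Then $\pi x$ is within $\lambda_T^{-1+o(1)}$ of an element of $\mathbb CF$ of degree at most $\lambda_T^2$.*

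Start with the constant weight $\rho=1/\lambda_T$, and apply (13) successively to $\Psi_1^{-1},\dots,\Psi_T^{-1}$. The blocks $X$ keep the weight $1/\lambda_T$. Before step $s$, the blocks $U$ have weight at most $\lambda_s/\lambda_T$, so (13) applies each time. Thus $D_\rho(\pi_Tx)\le(CT^4)^T/\lambda_T$. Truncate the Fourier series of $\pi_Tx$ and use (14). This proves the claim.

By Claim 4.5a, $\pi$ is onto. Choose free elements $h_1,h_2,h_3\in H$, and enumerate $\langle h_1,h_2\rangle$ as $v_1,v_2,\dots$ in order of length. The elements $v_ah_3v_a^{-1}$ are free and have length $O(\log(a+1))$ in $H$. Identify them with the $z_a$, and let $Z$ be the group they generate. Then
$$H*F_n=H*_ZF_0,\qquad H*F_m=H*_ZF.$$
Since $\pi$ fixes $LZ$, we may define $\theta=\mathrm{id}*_{LZ}\pi^{-1}$. It fixes $H$.

The approximants in both claims involve only those $z_a$ with $a\le d(d+1)\lambda_T^2$. So they are supported in balls of radius $R_T=\lambda_T^{2+o(1)}$ in $H*F_n$ and $H*F_m$ respectively. Since $R_{T+1}=R_T^{1+o(1)}$, we obtain, as $R\to\infty$,
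$$\sum_{|g|>R}|(\theta y)(g)|^2\le R^{-\gamma+o(1)},\qquad\sum_{|g|>R}|(\theta^{-1}x)(g)|^2\le R^{-1+o(1)}.$$
These tail bounds give the stated moments. ∎

**Corollary 4.6.** *Let $\alpha>0$.*

*(a) The first ℓ²-Betti number of finitely generated groups is preserved by all isomorphisms that are $\alpha$-integrable in both directions if and only if $\alpha\ge1$.*

*(b) For $\alpha<1$, the factor $\alpha$ in Theorem 3.3 cannot be replaced by a larger number. This remains so if $\theta^{-1}$ is required to have finite moments of every order less than $1$.*

*Proof.* Let $\alpha<\alpha'<1$, and choose $p,q$ with $\alpha<p/(p+q)<\alpha'$. Apply Theorem 4.5 with $H=F_2$. For large $d$,
$$\frac{\beta_1(H*F_n)}{\beta_1(H*F_m)}=\frac{1+p(d+1)}{1+p(d+1)+qd}<\alpha'.$$
This proves (b) and the necessity in (a). The sufficiency is Theorem 2.4. ∎
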